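\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title[Liouville systems with arbitrary coupling]{Degree counting for singular Liouville systems with arbitrary symmetric coupling and arbitrary sources}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemann surface $M$ of area one we consider the system
\[
\Delta_g u_i+\sum_{j=1}^na_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big)=4\pi\sum_{l=1}^N\gamma_{il}(\delta_{p_l}-1),\qquad i=1,\dots,n.
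\]
Gu and Zhang computed its Leray--Schauder degree when $A=(a_{ij})$ is symmetric, nonnegative, irreducible and invertible, $A^{-1}$ satisfies a strong interaction condition, and $\gamma_{il}$ does not depend on $i$. We keep only the symmetry of $A$. For all $\gamma_{il}>-1$ we prove an a priori estimate and a degree formula for $\rho$ outside a closed set $\Gamma$. This set has measure zero if $A$ has nonnegative entries or is positive semidefinite. For nonnegative $A$ the degree is a finite sum of binomial coefficients in $\chi(M)-N$ times Euler characteristics of explicit semialgebraic sets. For the Toda system of any simple Lie algebra it is generated by a product of Weyl numerators and a power of the Weyl denominator.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected Riemann surface of area one. The subject of this article is the system
\begin{equation}\label{sys0}
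\Delta_gu_i^*+\sum_{j=1}^na_{ij}\rho_j\Big(\frac{h_j^*e^{u_j^*}}{\int_Mh_j^*e^{u_j^*}}-1\Big)=4\pi\sum_{l=1}^N\gamma_{il}(\delta_{p_l}-1),\quad i\in I=\{1,\dots,n\}.
\end{equation}
Here the $h_j^*$ are positive $C^1$ functions, the $p_l$ are distinct points, $\gamma_{il}>-1$, and $\rho\in\R^n_+=[0,\infty)^n$. Throughout, $A=(a_{ij})$ is a real symmetric matrix. When $A$ is nonnegative, meaning that all $a_{ij}\ge0$, (\ref{sys0}) is a Liouville system. Such systems describe mean field limits of point vortices, Chern--Simons vortices and chemotaxis of several species; see \cite{CSW,GZ} and the references there.

Let $G$ be the Green's function, with $-\Delta_gG(\cdot,p)=\delta_p-1$ and $\int_MG(\cdot,p)=0$. Put
\[
u_i=u_i^*+4\pi\sum_l\gamma_{il}G(\cdot,p_l),\qquad h_i=h_i^*e^{-4\pi\sum_l\gamma_{il}G(\cdot,p_l)} .
\]
After subtracting constants, (\ref{sys0}) becomes
\begin{equation}\label{sys}
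\Delta_gu_i+\sum_{j}a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\Big)=0,\qquad\int_Mu_i=0,\qquad i\in I.
\end{equation}
Inverting $\Delta_g$ turns (\ref{sys}) into $u=T(u)$ with $T$ compact on $C(M)^n$. If the solutions are bounded, $d_\rho$ denotes the Leray--Schauder degree of $\Id-T$ on a large ball. Working in $H^1$ gives the same number. If $d_\rho\ne0$ there is a solution.

For one equation $d_\rho$ was found by Chen and Lin \cite{CL1,CL2}. Lin and Zhang \cite{LZ} treated Liouville systems without sources under two hypotheses on $A$ and $A^{-1}=(a^{ij})$:
\begin{align*}
(H1):&\quad A\text{ is symmetric, nonnegative, irreducible and invertible};\\
(H2):&\quad a^{ii}\le0,\qquad a^{ij}\ge0\ \ (i\ne j),\qquad \textstyle\sum_ja^{ij}\ge0 .
\end{align*}
Gu and Zhang \cite{GZ} allowed sources of equal strengths, $\gamma_{il}=\gamma_l$. Let $0=n_0<n_1<\cdots$ be the numbers $m+\sum_{l\in S}(1+\gamma_l)$, where $m\ge0$ is an integer and $S\subset\{1,\dots,N\}$. Under $(H1)$ and $(H2)$ they proved that
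\begin{equation}\label{gz}
d_\rho=\sum_{j\le k}b_j\quad\text{if}\quad 8\pi n_k<\frac{\rho\cdot A\rho}{\sum_i\rho_i}<8\pi n_{k+1},
\end{equation}
where $\sum_jb_jx^{n_j}=(1-x)^{\chi(M)-N}\prod_l(1-x^{1+\gamma_l})$. Gu \cite{Gu} extended this to a class of nonsymmetric $2\times2$ matrices, again with equal strengths. The critical parameters themselves are studied in \cite{HZ,AFHZ}. For the $SU(3)$ Toda system, whose matrix has negative entries, the degree was recently computed by Lee, Li, Wei, Yang and Zhang \cite{LLWYZ1,LLWYZ2}, and on surfaces with boundary by Hu, Wang and Zhang \cite{HWZ}.

The role of $(H2)$ and of the equal strengths is to make the masses at different blowup points proportional. Without them this fails, and so does (\ref{gz}). The purpose of this article is to find the critical set and the degree with no assumption other than the symmetry of $A$.

For vectors we write $|\sigma|=\sum_i|\sigma_i|$, and inequalities are meant in each component. Let
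\[
\mu^0=(1,\dots,1),\qquad\mu^l=(1+\gamma_{1l},\dots,1+\gamma_{nl}),\qquad
\Lambda_\mu(\sigma)=8\pi\mu\cdot\sigma-\sigma\cdot A\sigma,
\]
and $\Lambda_l=\Lambda_{\mu^l}$. We fix $\epsilon_0>0$ such that
\begin{equation}\label{eps0}
\Lambda_l(\sigma)>0\quad\text{for }\sigma\in\R^n_+,\ 0<|\sigma|<\epsilon_0,\ 0\le l\le N.
\end{equation}

The critical set is described by trees, which record how the mass is distributed over the scales. Let $\cT\ne\{o\}$ be a finite metric tree with root $o$. Let $\cT_1,\dots,\cT_N$ be arcs starting at $o$, possibly reduced to $o$, any two of which meet only at $o$. Set $\mu=\mu^l$ on $\cT_l\setminus\{o\}$ and $\mu=\mu^0$ elsewhere. Given finite nonnegative measures $\nu=(\nu_1,\dots,\nu_n)$ on $\cT$, let
\[
\sigma(\xi)=\nu(\{\xi':\xi\in[o,\xi']\}),\qquad w(\xi)=\int_o^\xi(A\sigma-4\pi\mu)\,ds .
\]

\begin{defn}
The tree is \emph{balanced} if
\begin{itemize}
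\item[(B1)] $\sigma\ne0$ and $\Lambda_\mu(\sigma)=0$ almost everywhere with respect to length;
\item[(B2)] there is $t\in\R^n$ such that, for each $i$, $w_i\le t_i$ on $\cT$ and $w_i=t_i$ on the support of $\nu_i$.
\end{itemize}
The \emph{critical set} $\Gamma\subset\R^n_+$ consists of the total masses $\nu(\cT)$ of balanced trees.
\end{defn}

The set $\Gamma$ depends only on $A$ and the $\gamma_{il}$. Recall that $A$ is \emph{copositive} if $\sigma\cdot A\sigma\ge0$ on $\R^n_+$. Nonnegative matrices and positive semidefinite matrices are copositive.

\begin{thm}\label{thm-apriori}
The set $\Gamma$ is closed. If $\rho$ stays in a compact subset of $\R^n_+\setminus\Gamma$ and the $\log h_i^*$ stay bounded in $C^1$, then the solutions of (\ref{sys}) are uniformly bounded.

If $A$ is copositive, $\Gamma$ is a countable union of semialgebraic sets of dimension at most $n-1$, so it has measure zero and is nowhere dense. If $A$ is nonnegative, $\Gamma\cap\{|\rho|\le C\}$ is semialgebraic for every $C$.
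\end{thm}

For $J\subset I$ let $\tau_J$ be the vector $\tau$ with the coordinates outside $J$ replaced by zero. Put
\[
W_l=\{\tau\in\R^n_+:\ \Lambda_l(\tau_J)<0\text{ for some }J\subset I\},\qquad0\le l\le N.
\]
For $l=0$ these are the supercritical masses of Chipot, Shafrir and Wolansky \cite{CSW}. For $m\ge0$ and $S\subset\{1,\dots,N\}$ consider the semialgebraic set
\[
P_{m,S}(\rho)=\Big\{(\tau^a)\in W_0^m\times\prod_{l\in S}W_l:\ \sum_a\tau^a\le\rho\Big\}.
\]
It is a point if $m+\#S=0$, and it is empty if $m+\#S>|\rho|/\epsilon_0$. By $\chi$ we always mean the alternating sum of the rational Betti numbers. Our main result is the following.

\begin{thm}\label{thm-main}
Let $A$ be symmetric and nonnegative, let $\gamma_{il}>-1$ be arbitrary, and let $\rho\notin\Gamma$. Then
\begin{equation}\label{main}
d_\rho=\sum_{m\ge0}\ \sum_{S\subset\{1,\dots,N\}}(-1)^{m+\#S}\binom{\chi(M)-N}{m}\chi\big(P_{m,S}(\rho)\big),
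\end{equation}
where $\binom xm=x(x-1)\cdots(x-m+1)/m!$.
\end{thm}

Rescaling the $\rho_j$ extends the theorem to products of a symmetric and a positive diagonal matrix. This covers all nonnegative $2\times2$ matrices with $a_{12}a_{21}>0$. The next statement shows how (\ref{main}) contains (\ref{gz}).

\begin{cor}\label{cor}
Let $A$ be nonnegative, and suppose that for $l=0,\dots,N$
\begin{equation}\label{cnd}
x\cdot Ax\le0\quad\text{whenever}\quad\mu^l\cdot x=0 .
\end{equation}
\begin{itemize}
\item[(i)] For $m+\#S>0$, $\chi(P_{m,S}(\rho))$ is $1$ if $\rho$ lies in the Minkowski sum $mW_0+\sum_{l\in S}W_l$, and $0$ otherwise.
\item[(ii)] If $\gamma_{il}=\gamma_l$, then $\Gamma=\bigcup_{k\ge1}\{\rho\ne0:\rho\cdot A\rho=8\pi n_k|\rho|\}$ and (\ref{gz}) holds.
\end{itemize}
When $\gamma_{il}=\gamma_l$, condition (\ref{cnd}) follows from $(H1)$ and $(H2)$.
\end{cor}

Here are three examples with $n=2$. For equal strengths, (\ref{cnd}) reads $a_{11}+a_{22}\le2a_{12}$, whereas $(H2)$ requires $\max(a_{11},a_{22})\le a_{12}$. For $a_{11}=a_{22}=0$ and $a_{12}=1$, (\ref{cnd}) holds for all strengths, and for $m+\#S>0$ we have $\chi(P_{m,S})=1$ exactly when
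\[
\Big(\frac{\rho_1}{4\pi}-m-\sum_{l\in S}\mu_2^l\Big)_+\Big(\frac{\rho_2}{4\pi}-m-\sum_{l\in S}\mu_1^l\Big)_+>\Big(m+\sum_{l\in S}\sqrt{\mu_1^l\mu_2^l}\Big)^2 .
\]
Finally let $A$ be the identity, $N=0$ and $8\pi<\rho_1,\rho_2<16\pi$. Then $P_{1,\emptyset}$ is contractible, $P_{2,\emptyset}$ has two contractible components, and $P_{3,\emptyset}$ is empty. So (\ref{main}) gives $(1-\chi(M))^2$, as it must for two uncoupled equations, while (\ref{gz}) would give $1-\chi(M)$.

The sign of the $a_{ij}$ enters only in the last step of the proof of (\ref{main}). Let $l(a)\in\{0\}\cup S$ be the label of the $a$-th factor of $W_0^m\times\prod_{l\in S}W_l$. Let $Z_{m,S}(\rho)$ be the set of tuples of nonincreasing maps $\sigma^a:(0,1)\to\R^n_+$ such that
\[
\sum_a\sigma^a\le\rho,\qquad\int_0^1\Lambda_{l(a)}(\sigma^a(s))\,ds<0\quad\text{for every }a,
\]
with the $L^1$ topology.

\begin{thm}\label{thm-general}
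Let $A$ be any real symmetric matrix and $\rho\notin\Gamma$. Then each $Z_{m,S}(\rho)$ has finite dimensional rational homology, and (\ref{main}) holds with $Z_{m,S}$ in place of $P_{m,S}$. In particular, on a torus without sources $d_\rho=1$ and (\ref{sys}) has a solution.
\end{thm}

For Toda systems the answer is a generating function. Let $\alpha_1,\dots,\alpha_n$ be the simple roots of a complex simple Lie algebra with Weyl group $\mathcal W$, and let $a_{ij}=(\alpha_i,\alpha_j)$. The usual form with the Cartan matrix is obtained by rescaling the $\rho_j$. Define $\beta^l$, and $\kappa^l(v)\in\R^n_+$ for $v\in\mathcal W$, by
\[
(\beta^l,\alpha_i)=\mu^l_i,\qquad\beta^l-v\beta^l=\sum_i\kappa_i^l(v)\alpha_i .
\]
With $x^\kappa=\prod_ix_i^{\kappa_i}$, put
\[
\cG_l(x)=\sum_{v\in\mathcal W}\det(v)\,x^{\kappa^l(v)},\qquad
\cG_0^{\chi(M)-N}\prod_{l=1}^N\cG_l=\sum_\kappa b_\kappa x^\kappa .
\]

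\begin{thm}\label{thm-toda}
Let $a_{ij}=(\alpha_i,\alpha_j)$ and $\rho\in(0,\infty)^n$. Suppose that $\rho\notin\Gamma$ or, more generally, that the solutions of (\ref{sys}) are uniformly bounded for parameters near $\rho$. Then
\[
d_\rho=\sum_{4\pi\kappa<\rho}b_\kappa .
\]
\end{thm}

For $SU(3)$ this is the formula of \cite{LLWYZ1,LLWYZ2}. If $\chi(M)\le0$ and the $\gamma_{il}$ are nonnegative integers, Weyl's denominator and character formulas show that $1/\cG_0$ and $\cG_l/\cG_0$ have nonnegative coefficients. Then $d_\rho\ge1$ and a solution exists.

We do not claim that blowup occurs at every point of $\Gamma$, and we do not know whether $\Gamma$ has measure zero when $A$ is not copositive. For copositive $A$ the complement of $\Gamma$ is dense, so our formulas determine the degree at every parameter near which the solutions are uniformly bounded.

The proofs use neither a classification of entire solutions nor the scalar degree formula. The a priori estimate comes from the Pohozaev identity at all scales, derived by symmetrizing the Green's function as in Ohtsuka and Suzuki \cite{OS}. To compute the degree we multiply the weights by $e^{-\lambda V}$, where $V$ is a Morse function, in the spirit of Witten \cite{Wi}. This confines the mass to disks around the critical points of $V$. A separation into disjoint charts by deforming the kernel is also used in \cite{HWZ}. We choose $V$ with a large prime number $q$ of saddles. Rotating the other disks and permuting the saddles shows that $d_\rho$ is congruent modulo $q$ to the degree of a radial problem, which we compute by Morse theory. Symmetry was used earlier by Malchiodi and Ruiz \cite{MR} to find the parity of a Toda degree.

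The article is arranged as follows. Section two contains the blowup analysis and the study of $\Gamma$. In section three we compute the radial degree and reduce (\ref{sys}) to it. The main theorems are proved in section four.

\section{Asymptotic behavior of blowup solutions}

We shall need to deform the kernel and to cut off the weights. Let $K=G+R$ with $R\in C^1(M\times M)$. Let $\theta:M\to[0,1]$ be measurable and equal to $1$ on a nonempty open set $\Omega$. For $u\in C(M)^n$ put
\begin{equation}\label{gen}
f_i=\frac{\rho_i\theta h_ie^{u_i}}{\int_M\theta h_ie^{u_i}},\qquad T(u)(x)=\int_MK(x,y)Af(y)\,dV_g(y).
\end{equation}
Since $h_i\in L^r$ for some $r>1$, the map $T$ is compact. System (\ref{sys}) is the case $R=0$, $\theta=1$. Every fixed point satisfies
\begin{equation}\label{L1}
\|u\|_{L^1}\le C(1+\|R\|_\infty)|\rho|,
\end{equation}
where $C$ does not depend on the weights.

\subsection{The Pohozaev identity}

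\begin{lem}\label{poh}
Let $u=T(u)$, and let $X$ be a smooth vector field with compact support in $\Omega$ that vanishes at all $p_l$. Then
\[
\sum_i\int_M(\operatorname{div}X+X\cdot\nabla\log h_i)f_i+\iint K_X(x,y)\,f(x)\cdot Af(y)=0,
\]
where $K_X=\frac12\big(X(x)\cdot\nabla_xG+X(y)\cdot\nabla_yG\big)+X(x)\cdot\nabla_xR$. Moreover
\[
|K_X|\le C(1+\|R\|_{C^1})\|X\|_{C^1}.
\]
\end{lem}

\noindent{\bf Proof:} Near $p_l$ we have $|f|\le Cd(\cdot,p_l)^{-2+\delta}$ for some $\delta>0$. Hence $|X(x)|\int d(x,y)^{-1}|f(y)|\,dV_g(y)$ is bounded, and the flux of $f_iX$ through small circles around $p_l$ tends to zero. Thus $\sum_i\int\operatorname{div}(f_iX)=0$. Insert $\nabla f_i=f_i(\nabla\log h_i+\nabla u_i)$ and $u=T(u)$, and symmetrize the term containing $G$, using $a_{ij}=a_{ji}$. This gives the identity. In an isothermal chart $G(x,y)+\frac1{2\pi}\log|x-y|$ is smooth, so the singular part of $K_X$ is
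\begin{equation}\label{KX}
-\frac1{4\pi}\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.
\end{equation}
The bound follows. $\Box$

\subsection{The limit tree}

\begin{prop}\label{blowup}
Let $u^k$ be fixed points of (\ref{gen}) with data $\rho^k,R^k,\theta^k,h^{*k}$. Assume that $\rho^k\to\rho$, that $R^k$ and $\log h_i^{*k}$ are bounded in $C^1$, and that $\Omega$ is independent of $k$. If $M_k=\|u^k\|_\infty\to\infty$ and $u^k$ is uniformly bounded outside a compact set $\Omega_0\subset\Omega$, then $\rho\in\Gamma$.
\end{prop}

\noindent{\bf Proof:} All limits in $k$ are taken along a fixed free ultrafilter. For sequences $x=(x_k)$, $y=(y_k)$ in $M$ and $s>0$ let
\begin{gather*}
B_k(x,s)=B(x_k,e^{-2\pi sM_k}),\qquad\sigma(x,s)=\lim\int_{B_k(x,s)}f^k,\\
(x|y)=\lim\frac{\log^+(1/d(x_k,y_k))}{2\pi M_k}\in[0,\infty].
\end{gather*}
We regard $p_l$ as a constant sequence. The triangle inequality gives $(x|z)\ge\min\{(x|y),(y|z)\}$. The function $\sigma(x,\cdot)$ is nonincreasing, and it agrees with $\sigma(y,\cdot)$ at its points of continuity in $(0,(x|y))$.

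By (\ref{L1}) and Jensen's inequality on $\Omega$, the denominators in (\ref{gen}) are bounded below. So there is $c>0$ with
\begin{equation}\label{tail}
\int_{B_k(x,s)}|f^k|\le Ce^{M_k(1-cs)} .
\end{equation}
Hence $\ell(x)=\sup\{s:\sigma(x,s)\ne0\}$ is at most $1/c$; here $\sup\emptyset=0$. Outside $\Omega_0$ we have $f_i^k\le Ch_i^k$. Therefore $\lim x_k\in\Omega_0$ if $\ell(x)>0$, and then the balls $B_k(x,s)$ lie in $\Omega$.

\medskip
\noindent\emph{Step 1: the identity at each scale.} Let $s<\ell(x)$ be a point of continuity of $\sigma(x,\cdot)$, different from all $(x|p_l)$. Put $\mu=\mu^l$ if $s<(x|p_l)$, and $\mu=\mu^0$ if there is no such $l$. We claim that
\begin{equation}\label{scale}
\Lambda_\mu(\sigma(x,s))=0 .
\end{equation}
In the first case we may take $x_k=p_l$. In an isothermal chart let
\[
X_k(z)=(z-x_k)\,\psi(|z-x_k|/r_k),\qquad r_k=e^{-2\pi sM_k},
\]
where $\psi$ is a cutoff equal to $1$ near $0$. These fields are bounded in $C^1$ and $|X_k|\le Cr_k$. In the second case $r_k/d(x_k,p_l)\to0$ for all $l$. So in both cases Lemma \ref{poh} applies, with uniformly bounded coefficients.

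Split $M$ into the inner ball $B_k(x,s+\epsilon)$, the exterior of $B_k(x,s-\epsilon)$, and the annulus between them. On the inner ball $\operatorname{div}X_k+X_k\cdot\nabla\log h_i^k\to2\mu_i$, and in the exterior $X_k=0$. By (\ref{KX}), $K_{X_k}\to-1/4\pi$ if both variables are in the inner ball, and $K_{X_k}\to0$ if one of them is in the exterior. These limits are uniform. The limiting mass of the annulus tends to zero with $\epsilon$. We obtain $2\mu\cdot\sigma-\frac1{4\pi}\sigma\cdot A\sigma=0$, which is (\ref{scale}). By (\ref{eps0}) and monotonicity, $|\sigma(x,s)|\ge\epsilon_0$ for all $s<\ell(x)$.

\medskip
\noindent\emph{Step 2: the tree.} Take a root $o$ and all pairs $[x,s]$ with $0\le s<\ell(x)$. Identify $[x,0]$ with $o$, and $[x,s]$ with $[y,s]$ when $s\le(x|y)$. Use $s$ as arclength, and order the points by moving away from $o$.

If $[x,s]$ and $[y,s']$ are incomparable, then $(x|y)<\min(s,s')$, so the corresponding balls are disjoint. Thus a family of pairwise incomparable points other than $o$ has at most $|\rho|/\epsilon_0$ members. Take such a family of maximal size. Every point is comparable to one of its members, and the points comparable to a given member form an interval. Hence the completion $\cT$ of our space is a finite metric tree.

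For a sequence $y$ let $\xi(y)\in\cT$ be the end of the arc $\{[y,s]:s<\ell(y)\}$, with $\xi(y)=o$ if $\ell(y)=0$. Set $\cT_l=[o,\xi(p_l)]$. The function $\sigma$ is well defined on $\cT$ off a countable set and is nonincreasing along edges. At a vertex its incoming value is at least the sum of its outgoing values, and at $o$ the sum of the outgoing values is at most $\rho$. So $\sigma$ comes from a measure $\nu$ with $\nu(\cT)=\rho$. Step 1 gives (B1).

\medskip
\noindent\emph{Step 3: the potential.} For every sequence $y$, Fubini's theorem gives
\[
\frac{u^k(y_k)}{M_k}=\int_0^\infty\Big(A\int_{B_k(y,s)}f^k\Big)ds+o(1).
\]
The inner integrals are bounded, monotone in $s$, and satisfy (\ref{tail}). Comparing with Riemann sums, we can pass to the limit:
\begin{equation}\label{pot}
\lim\frac{u^k(y_k)}{M_k}=\int_o^{\xi(y)}A\sigma\,ds .
\end{equation}
Taking $y_k$ to be a maximum point of $|u^k|$, we see that $\cT\ne\{o\}$. Next, $\int_{B(x,r)}h_i^k$ is comparable to $r^2\prod_l\max\{r,d(x,p_l)\}^{2\gamma_{il}}$. So for $0<s<\ell(x)$,
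\begin{equation}\label{vol}
\lim\frac1{M_k}\log\int_{B_k(x,s)}h_i^k=-4\pi\int_o^{[x,s]}\mu_i\,ds .
\end{equation}

\medskip
\noindent\emph{Step 4: proof of} (B2). Let $t_i=\lim M_k^{-1}\log\int_M\theta^kh_i^ke^{u_i^k}$. Fix $\xi\in\cT$ and let $\mathcal N$ be its $\epsilon$-neighborhood. We take $\epsilon$ small and such that the boundary points of $\mathcal N$ are points of continuity of $\sigma$ inside edges. Let $B_k^0$ be balls representing the boundary point on the side of the root, with $B_k^0=M$ if $\xi=o$. Let $E_k$ be $B_k^0$ minus balls representing the other boundary points. Then $\lim\int_{E_k}f^k=\nu(\mathcal N)$, and $\xi(y)\in\overline{\mathcal N}$ whenever $y_k\in E_k$.

Apply (\ref{pot}) to points where $u_i^k$ is almost maximal, or almost minimal, on $E_k$. By (\ref{vol}) and $\mu_i>0$, the removed balls carry a negligible part of $\int_{B_k^0}\theta^kh_i^k$. Therefore
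\[
\lim\frac1{M_k}\log\int_{E_k}\theta^kh_i^ke^{u_i^k}=w_i(\xi)+O(\epsilon).
\]
It follows that $w_i(\xi)\le t_i$. If the inequality is strict, it also follows that $\nu_i(\mathcal N)=0$ for small $\epsilon$. This is (B2). $\Box$

\subsection{The size of the critical set}

For a balanced tree of mass $\rho$, (B2), Fubini's theorem and (B1) give
\begin{equation}\label{trho}
t\cdot\rho=\int_\cT w\cdot d\nu=\int_\cT(A\sigma-4\pi\mu)\cdot\sigma\,ds=4\pi\int_\cT\mu\cdot\sigma\,ds>0 .
\end{equation}

\begin{prop}\label{size}
The set $\Gamma$ has the properties stated in Theorem \ref{thm-apriori}.
\end{prop}

\noindent{\bf Proof:} Take as vertices the root, the leaves, the branch points and the ends of the $\cT_l$. Each leaf other than the root has mass at least $\epsilon_0$, so the number of vertices is bounded in terms of $|\rho|$.

Consider balanced trees whose masses converge. Dilate them to have total length one, and take $t_i=\max w_i$. Along a subsequence the combinatorial type is fixed, the edge lengths converge, and $\sigma$ converges almost everywhere by Helly's theorem. Collapse the edges of limiting length zero. The relations $|\sigma|\ge\epsilon_0$, $\Lambda_\mu(\sigma)=0$ and $\int(t_i-w_i)\,d\nu_i=0$ pass to the limit. Thus $\Gamma$ is closed.

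Call an open subinterval of an edge \emph{flat} if there is $J\subset I$ such that, on this interval, $\nu_j=0$ for $j\notin J$ and $w_j=t_j$ for $j\in J$. If $A$ is nonnegative, each $w_i$ is concave on an edge, so $\{w_i=t_i\}$ is an interval. The endpoints of these intervals cut the edge into at most $2n+1$ flat pieces.

If $A$ is copositive, each edge is still cut into finitely many flat pieces. By compactness it is enough to show that every point $s_*$ has flat one-sided neighborhoods. We treat the right side, the left being similar. Let $J$ be the set of $j$ such that $\nu_j((s_*,s))>0$ for all $s>s_*$. For $s$ near $s_*$ we have $\sigma(s)=\sigma_*-\tau(s)$, where $\sigma_*=\sigma(s_*+)$ and $\tau(s)\ge0$ has support $J$. For $j\in J$, $w_j=t_j$ at points decreasing to $s_*$. So $w_j(s_*)=t_j$ and the right derivative $(A\sigma_*-4\pi\mu)_j$ vanishes. Consequently
\[
0=\Lambda_\mu(\sigma_*-\tau)-\Lambda_\mu(\sigma_*)=-\tau\cdot A\tau .
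\]
By copositivity $\tau$ minimizes the quadratic form on $\R^n_+$, so $(A\tau)_j=0$ for $j\in J$. Hence $w_j'=0$ for $j\in J$, as required.

On a flat interval $\sigma$ takes values in an affine space on which $\sigma_j$ is fixed for $j\notin J$ and $\partial_j\Lambda_\mu=0$ for $j\in J$. The function $\Lambda_\mu$ is constant on this space. So replacing $\sigma$ by its average over the interval preserves (B1). This replacement moves the mass of the interval to its endpoints and replaces $w$ by its linear interpolant, so it preserves (B2) too. After adding finitely many vertices, we may thus assume that $\nu$ consists of atoms $\nu_v$ at the vertices. Then $\sigma$ has a constant value $\sigma_e$ on each edge $e$.

For a fixed combinatorial type, the edge lengths $\ell_e$, the atoms $\nu_v$ and $t$ range over a semialgebraic set. Divide it into finitely many smooth semialgebraic pieces, on each of which every $\nu_{v,i}$ is either positive or identically zero. On a piece, (B2) gives $\sum_v(w(v)-t)\cdot d\nu_v=0$. Hence
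\[
t\cdot d\rho=\sum_vw(v)\cdot d\nu_v=\sum_e\ell_e(A\sigma_e-4\pi\mu_e)\cdot d\sigma_e=-\frac12\sum_e\ell_e\,d\big(\Lambda_{\mu_e}(\sigma_e)\big)=0 .
\]
By (\ref{trho}), $t\ne0$. So the map $\rho=\sum_v\nu_v$ has rank at most $n-1$, and its image is semialgebraic of dimension at most $n-1$. There are countably many types, and finitely many suffice if $A$ is nonnegative and $|\rho|\le C$. $\Box$

\section{Reduction to a radial system}

In this section $\rho\notin\Gamma$ is fixed and all $\rho_i>0$. We use the standard properties of the fixed point index for compact maps of absolute neighborhood retracts \cite{GD}.

\subsection{The radial system}

A \emph{list} is a finite set $\cB$ with labels $l(a)\in\{0,\dots,N\}$, in which each nonzero label occurs at most once. We write $Z_\cB$ for the corresponding space $Z_{m,S}(\rho)$. For $\cB\ne\emptyset$ and $1\le L\le\infty$, let $Y_L$ be the star formed by joining at $0$ one copy of $[0,L]$ for each $a\in\cB$. For $u=(u^a)\in C(Y_\infty)^n$ put
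\begin{equation}\label{rad}
\begin{gathered}
w^a=u^a-4\pi\mu^{l(a)}s,\qquad f_i^a=\frac{\rho_ie^{w_i^a}}{\int_{Y_L}e^{w_i}}\,1_{[0,L]},\\
\sigma^a(s)=\int_s^\infty f^a,\qquad T_L(u)^a(s)=\int_0^sA\sigma^a .
\end{gathered}
\end{equation}
The maps $T_L$ are compact, and $T_L\to T_\infty$ uniformly on bounded sets. In the variable $|z|=e^{-2\pi s}$, the equation $u=T_\infty(u)$ is the radial Dirichlet problem on a disjoint union of unit disks which share the total mass $\rho$.

At a fixed point of $T_L$ we have, on each leg, $w'=-\frac12\nabla\Lambda_{l(a)}(\sigma)$ and $\sigma'=-f$. It follows that
\begin{equation}\label{energy}
\Lambda_{l(a)}(\sigma^a)=2|f^a|-2|f^a(L)|\quad\text{on }[0,L].
\end{equation}
Set $\omega=2\sum_a|f^a(L)|$, which is zero if $L=\infty$. Fix $b\ge1$ with $|A\sigma-4\pi\mu^l|\le b$ for all $l$ and $0\le\sigma\le\rho$. At a fixed point $\log f_i$ is $b$-Lipschitz on $Y_L$, so $f_i\le C$ with $C$ independent of $L$.

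\begin{lem}\label{radbound}
There are $R_0,c_0>0$, independent of $L$, such that every fixed point of $T_L$ with $\omega\le2c_0$ satisfies $\|u\|_\infty<R_0$.
\end{lem}

\noindent{\bf Proof:} Otherwise there are fixed points with $\omega_k\to0$ and $M_k=\|u^k\|_\infty\to\infty$. On $Y_{L_k}$ we have $f_i^k=f_i^k(0)e^{w_i^k}\le Ce^{M_k-cs}$, and $ce^{-M_k}\le f_i^k(0)\le C$. Pass to a subsequence along which $-M_k^{-1}\log f_i^k(0)\to t_i$ and $\sigma^k(M_k\,\cdot)$ converges in $L^1$. The limit $\sigma$ has bounded support, and it is not zero because $\|u^k\|_\infty=M_k$. Let $\cT$ be its support, with the legs of nonzero label as the arcs $\cT_l$.

By (\ref{energy}), the integral of $|\Lambda_{l(a)}(\sigma^{k,a}(M_ks))|$ over $[0,s_0]$ is at most $2|\rho|/M_k+s_0\omega_k$. This gives (B1). The functions $M_k^{-1}w^k(M_k\,\cdot)$ converge uniformly to $w=\int_0^s(A\sigma-4\pi\mu)$. The bound $f_i^k\le C$ gives $w_i\le t_i$ on $\cT$. Where $w_i<t_i$, the function $f_i^k$ is exponentially small in $M_k$. This gives (B2). So $\rho\in\Gamma$, a contradiction. $\Box$

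\medskip

In particular the degree $d(\cB)$ of $\Id-T_\infty$ on a large ball is defined.

\subsection{The degree of the radial system}

\begin{prop}\label{raddeg}
Each $Z_\cB$ has finite dimensional rational homology, and for $\cB\neq\emptyset$
\[
d(\cB)=\sum_{\cB'\subset\cB}(-1)^{\#\cB'}\chi(Z_{\cB'}).
\]
\end{prop}

\noindent{\bf Proof:} Let $\cX_\cB\subset L^1$ be the compact convex set of tuples of nonincreasing maps $\sigma^a:(0,1)\to\R^n_+$, $a\in\cB$, with $\sum_a\sigma^a\le\rho$. The functions
\[
\cE_a(\sigma)=\int_0^1\Lambda_{l(a)}(\sigma^a),\qquad\cE=\sum_a\cE_a
\]
are Lipschitz on $\cX_\cB$. Below, $o(1)$ denotes a quantity that tends to zero uniformly as $L\to\infty$.

\medskip
\noindent\emph{Step 1: a problem on a compact convex set.} For $L<\infty$ let $\cC$ be the set of positive Lipschitz maps $f:Y_L\to\R^n$ with $\int f=\rho$ and $|f_i'|\le bf_i$. It is compact and convex in $C(Y_L)^n$. Given a continuous $f\ge0$ of mass $\rho$, form $\sigma=\int_s^Lf$ and $u=\int_0^sA\sigma$, and let $\Phi(f)$ be the density which (\ref{rad}) assigns to $u$. The map $\Phi$ is Lipschitz and takes values in $\cC$. By commutativity of the index, corresponding sets of fixed points of $T_L$ and of $\Phi:\cC\to\cC$ have the same index. The total index of $\Phi$ is $1$.

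Define the affine map $\iota:\cC\to\cX_\cB$ by $\iota f=\sigma(L\,\cdot)$, and let
\[
F(f)=\cE(\iota f)+\frac2L\sum_i\int_{Y_L}f_i\log f_i .
\]
Since $f_i\le C$, Jensen's inequality shows that the last term is $o(1)$. At a fixed point, (\ref{energy}) gives $F=-\omega+o(1)$. If $\|u\|_\infty<R_0$, then $\omega=o(1)$ by (\ref{rad}). Otherwise $\omega>2c_0$ by Lemma \ref{radbound}. Thus, for each $c\in(0,c_0)$ and all large $L$,
\begin{equation}\label{gap}
\Phi\text{ has no fixed point with }-c_0\le F\le-c .
\end{equation}
Moreover the fixed points with $F>-c_0/2$ are those with $\|u\|_\infty<R_0$, and for large $L$ their index is $d(\cB)$. Hence
\[
d(\cB)=1-\operatorname{ind}(\Phi,\mathcal U),\qquad\mathcal U=\{F<-c_0/2\}.
\]

\medskip
\noindent\emph{Step 2: the index is an Euler characteristic.} The equation $\dot f=\Phi(f)-f$ defines a semiflow $\phi_\tau$ on $\cC$. Since $\nabla\Lambda_{l(a)}(\sigma)=-2w'$, an integration by parts gives
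\[
\frac{d}{d\tau}F=-\frac2L\sum_i\int_{Y_L}\big(\log\Phi_i(f)-\log f_i\big)\big(\Phi_i(f)-f_i\big).
\]
This is negative unless $\Phi(f)=f$. So $\phi_\tau$ has the same fixed points as $\Phi$ for $\tau>0$. The same is true of
\[
\Phi_\tau=\frac{\phi_\tau-e^{-\tau}\Id}{1-e^{-\tau}}=\frac1{1-e^{-\tau}}\int_0^\tau e^{r-\tau}\,\Phi\circ\phi_r\,dr .
\]
These maps send $\cC$ to itself and tend to $\Phi$ as $\tau\to0$. Following them up to $\tau=1$, and then the segment from $\Phi_1$ to $\phi_1$, we get $\operatorname{ind}(\Phi,\mathcal U)=\operatorname{ind}(\phi_1,\mathcal U)$.

The map $\phi_1$ sends $\mathcal U$ into a compact subset of $\mathcal U$ and is homotopic in $\mathcal U$ to the identity. For a compact self-map of an absolute neighborhood retract, the induced map in homology has finite dimensional eventual image and its Lefschetz number equals the index \cite{GD}. Hence $H_*(\mathcal U)$ is finite dimensional and $\operatorname{ind}(\Phi,\mathcal U)=\chi(\mathcal U)$. By (\ref{gap}) and compactness, the semiflow also shows that the inclusions among the sets $\{F<-c'\}$, $c\le c'\le c_0$, are homotopy equivalences.

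\medskip
\noindent\emph{Step 3: passing from $F$ to $\cE$.} An element $\sigma\in\cX_\cB$ determines a measure $\nu$ of mass $\rho$ on $Y_L$ with tails $\sigma^a(s/L)$, the remaining mass being placed at $0$. Put
\[
(\jmath\sigma)(x)=\int_{Y_L}\frac{e^{-d(x,y)}}{\int_{Y_L}e^{-d(x',y)}dx'}\,d\nu(y).
\]
This defines a continuous map $\jmath:\cX_\cB\to\cC$. It moves mass by a bounded mean distance, so $\|\iota\jmath\sigma-\sigma\|_{L^1}\le C/L$. Therefore $\cE$ varies by $o(1)$ on the segment from $\sigma$ to $\iota\jmath\sigma$, and $F$ varies by $o(1)$ on the segment from $f$ to $\jmath\iota f$.

Fix $c_0>c_1>c_2>0$ and take $L$ large. The inclusion $\{\cE<-c_1\}\subset\{\cE<-c_2\}$ is homotopic to $\iota\jmath$, which factors through $\{F<-(c_1+c_2)/2\}$. The homotopy equivalence $\{F<-c_0\}\subset\{F<-c_2/2\}$ is homotopic to $\jmath\iota$, which factors through the first inclusion. So for every $j$ the map
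\[
H_j(\{\cE<-c_1\})\to H_j(\{\cE<-c_2\})
\]
has rank $\dim H_j(\mathcal U)$ for all large $L$. This rank is then independent of $c_1$ and $c_2$, so it is the dimension of the direct limit $H_j(\{\cE<0\})$. Thus $\{\cE<0\}$ has finite dimensional homology, and
\[
d(\cB)=1-\chi(\{\cE<0\}).
\]

\medskip
\noindent\emph{Step 4: inclusion and exclusion.} Let $N_a=\{\cE_a<0\}\subset\cX_\cB$. For $r_a\in[0,1]$, replacing $\sigma^a(s)$ by $\sigma^a(s/r_a)$, extended by zero, multiplies $\cE_a$ by $r_a$. On $\bigcup_aN_a$ take
\[
r_a=1-\tau+\tau\,\frac{\cE_a^-}{\sum_{a'}\cE_{a'}^-},\qquad0\le\tau\le1,
\]
where $\cE_a^-=\max(-\cE_a,0)$. This homotopy preserves $\bigcup_aN_a$ and its subset $\{\cE<0\}$, and it ends in the latter. So the two sets are homotopy equivalent.

Let $\cB'\subset\cB$ be nonempty. Shrinking the $\sigma^a$ with $a\notin\cB'$ linearly to zero retracts $\bigcap_{\cB'}N_a$ onto $Z_{\cB'}$. It also retracts $\bigcup_{\cB'}N_a$ onto the corresponding union in $\cX_{\cB'}$. By Step 3 for the list $\cB'$, all these unions have finite dimensional homology. By Mayer--Vietoris and induction on $\#\cB'$, so do all the intersections, and $\chi(\bigcup_aN_a)$ is given by inclusion and exclusion. This proves the proposition. $\Box$

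\subsection{Localization at the critical points of a Morse function}

We use the following classical fact; see \cite{Ko,IV}. It reduces to finite dimensions by averaging a finite rank approximation over the group.

\begin{lem}\label{equiv}
Let $S^1$, or $\mathbb Z_q$ with $q$ prime, act continuously by linear isometries on a Banach space, with fixed subspace $E_0$. Let $O$ be a bounded invariant open set, and $T$ a compact equivariant map with no fixed point on $\partial O$. Then the degrees of $\Id-T$ on $O$ and on $O\cap E_0$ are equal for $S^1$, and congruent modulo $q$ for $\mathbb Z_q$.
\end{lem}

\begin{prop}\label{local}
Let $\cB_q$ be the list with the labels $1,\dots,N$ and with $\chi(M)-N+q$ labels $0$. For every sufficiently large prime $q$,
\[
d_\rho\equiv d(\cB_q)\pmod q .
\]
\end{prop}

\noindent{\bf Proof:} Put $\eta=(1+\max|a_{ij}|)^{-1}$ and take $q>|\rho|/\eta+N+2-\chi(M)$. By creating cancelling pairs of critical points and rearranging the levels \cite{Mi}, we find a self-indexing Morse function $V\ge0$ with exactly $q$ saddles. It has $\chi(M)+q$ local extrema. Compose $V$ with a diffeomorphism that carries small isothermal disks to Morse charts, and multiply it by a constant. In this way we arrange that:
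\begin{itemize}
\item every $p_l$ is a local extremum of $V$;
\item the critical points are the centers of disjoint isothermal disks $\{|z|\le1\}$;
\item on these disks $V$ equals $|z|^2$, $c+\operatorname{Re}z^2$ or $2c-|z|^2$, with one constant $c$.
\end{itemize}
Let $D(r)$ be the union of the disks $\{|z|\le r\}$, and $D'(r)$ the union of those around extrema. Choose $\delta>0$ with $V\ge2\delta$ outside $D'(1/4)$.

By Proposition \ref{blowup} with $\Omega_0=\Omega=M$, the degree $d_\rho$ is defined and does not depend on the $h_i^*$. So we may take $h_i=\tilde h_ie^{-\lambda V}$, where $\tilde h_i$ is fixed and $\tilde h_i\,dV_g$ is $|z|^{2\gamma_{il}}$ times Lebesgue measure on the disk around $p_l$, and Lebesgue measure on the other disks. The number $\lambda$ will be large, and the constants $C$ below do not depend on it.

Choose $K_1$ with $K_1-G$ smooth, such that $K_1=-\frac1{2\pi}\log|z-z'|$ for two points of the same disk and $K_1=0$ for points of different disks. Consider (\ref{gen}) with
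\[
K=(1-\tau)G+\tau K_1,\qquad\theta=1-\tau1_{M\setminus D(1)},\qquad0\le\tau\le1,
\]
and put $\mathsf m(u)=\int_{M\setminus D(1/4)}|f|$.

\medskip
\noindent\emph{Step 1: cutting the surface.} For $\tau=0$ apply Lemma \ref{poh} with $X=\nabla V$. Since $X(p_l)=0$, the functions $X\cdot\nabla\log\tilde h_i$ are bounded, and we get $\lambda\int|\nabla V|^2|f|\le C$. So every solution of (\ref{sys}) has $\mathsf m\le C/\lambda$.

Now let $\tau$ be arbitrary and let $u$ be a fixed point with $\mathsf m(u)\le\eta$. Use $X=\psi\nabla V$, where $\psi\ge0$ is supported in the interior of $D(1)$ and equals $1$ on $D(1/2)$. As before, the mass in $D(1/2)\setminus D(1/4)$ is at most $C/\lambda$. For $x\notin D(1/3)$ we have
\[
|u_i(x)|\le C+\frac1{2\pi\eta}\int_{M\setminus D(1/4)}\log^+\frac1{d(x,y)}\,|f(y)|\,dV_g(y).
\]
Jensen's inequality, as in \cite{BM}, gives $\int_{M\setminus D(1/3)}e^{2|u_i|}\le C$. By (\ref{L1}) and Jensen's inequality on $\{V<\delta\}$,
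\begin{equation}\label{denom}
\int_M\theta h_ie^{u_i}\ge C^{-1}e^{-\delta\lambda}.
\end{equation}
Hence $\|f\|_{L^2(M\setminus D(1/3))}\le Ce^{-\delta\lambda}$. It follows that $\mathsf m(u)\le C/\lambda$ and that $|u|\le C$ outside $D(1/2)$.

Fix $\lambda$ large. Then no fixed point has $\mathsf m=\eta$. Those with $\mathsf m<\eta$ are bounded uniformly in $\tau$, by Proposition \ref{blowup} with $\Omega_0=D(1/2)$. So $d_\rho$ is the degree at $\tau=1$ on the intersection $O$ of $\{\mathsf m<\eta\}$ with a large ball. At $\tau=1$ both $T(u)$ and $\mathsf m(u)$ depend only on $u|_{D(1)}$. We may therefore work in $C(D(1))^n$, extending fixed points to $M$ by $u=T(u)$.

\medskip
\noindent\emph{Step 2: symmetry.} The problem on $D(1)$ and the set $O$ are invariant under rotation of the disks of $D'(1)$, and under cyclic permutation of the $q$ saddle disks. Apply Lemma \ref{equiv} to these two actions in turn. Modulo $q$, we may restrict to functions which are radial on the disks of $D'(1)$ and the same on all saddle disks.

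\medskip
\noindent\emph{Step 3: removing the saddles.} In this subspace let the value of $\theta$ on the saddle disks decrease from $1$ to $0$. Consider any fixed point, with no assumption on $\mathsf m$. On each disk, $u$ is the potential of the mass in that disk alone. A saddle disk has mass at most $|\rho|/q<\eta$, so $\int e^{2|u_i|}\le C$ on it. On $D'(1)\setminus D'(1/4)$, radial symmetry gives $|u|\le C$. By (\ref{denom}),
\[
\|f\|_{L^2(M\setminus D'(1/4))}\le Ce^{-\delta\lambda}.
\]
So, if $\lambda$ was chosen large enough, all fixed points satisfy $\mathsf m<\eta$, and they are bounded outside $D'(1/2)$. Proposition \ref{blowup}, with $\Omega$ the interior of $D'(1)$, bounds them everywhere. Hence we can drop the condition $\mathsf m<\eta$ and discard the saddle disks without changing the degree.

Finally let $\lambda$ decrease to $0$. Radial fixed points remain bounded outside $D'(1/2)$, so Proposition \ref{blowup} applies once more. At $\lambda=0$ the substitution $|z|=e^{-2\pi s}$ gives the map $T_\infty$ for the list $\cB_q$. $\Box$

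\section{Proof of the main theorems}

\noindent{\bf Proof of Theorem \ref{thm-apriori}:} Combine Proposition \ref{size} with Proposition \ref{blowup} for $R=0$ and $\Omega_0=\Omega=M$. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{thm-general}:} If $\rho_i=0$, then $T$ does not depend on $u_i$. Deleting this component changes neither $d_\rho$ nor $Z_{m,S}(\rho)$. A balanced tree for the smaller system is balanced for the full one, with $t_i$ large. The case $\rho=0$ is trivial, so we may assume that all $\rho_i>0$.

By Propositions \ref{raddeg} and \ref{local}, for every large prime $q$,
\[
d_\rho\equiv\sum_{m,S}(-1)^{m+\#S}\binom{\chi(M)-N+q}{m}\chi(Z_{m,S}(\rho))\pmod q .
\]
By (\ref{eps0}), only terms with $m\le|\rho|/\epsilon_0$ occur. For $q>m$ and any integer $x$ we have $\binom{x+q}m\equiv\binom xm\pmod q$. So the two sides of the asserted formula are congruent modulo every large prime, and they are equal. $\Box$

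\medskip

\noindent{\bf Proof of Theorem \ref{thm-main}:} It remains to show that $Z=Z_{m,S}(\rho)$ and $P=P_{m,S}(\rho)$ have the same rational cohomology when $A$ is nonnegative. Let $\cB$ be the corresponding list. Let $\Delta$ be the set of tuples $(\tau^a)$ in $\R^n_+$ with $\sum_a\tau^a\le\rho$. Let $\Xi\subset L^1$ be the set of families of nonincreasing functions $\zeta_i^a:(0,1)\to[0,1]$.

The formula $\sigma_i^a=\tau_i^a\zeta_i^a$ defines a continuous surjection $\Delta\times\Xi\to\cX_\cB$ of compact metric spaces. Its fibers are contractible. Indeed, shrink to zero those $\zeta_i^a$ for which $\sigma_i^a=0$; what remains is homeomorphic to the convex set $\{\tau\in\Delta:\tau^a\ge\sigma^a(0+)\}$. Let $\hat Z$ be the preimage of $Z$. By the Vietoris--Begle theorem \cite{Sp}, $\hat Z$ and $Z$ have the same \v Cech cohomology. Both are open subsets of convex sets, so this is also their singular cohomology.

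Now project $\hat Z$ to $\Delta$. The fiber over $\tau$ is nonempty exactly when each $\Lambda_{l(a)}$ is negative somewhere in the box $[0,\tau^a]$. Since $a_{ii}\ge0$, the minimum over the box is attained at a vertex. So the image of $\hat Z$ is $P$.

Replace each $\zeta$ by its distribution function $\hat\zeta(r)=|\{\zeta>r\}|$. This is an isometry of $\Xi$ onto itself, and
\[
\int_0^1\zeta_i=\int_0^1\hat\zeta_i,\qquad
\int_0^1\zeta_i\zeta_j=\int_0^1\!\!\int_0^1\min\{\hat\zeta_i(r),\hat\zeta_j(r')\}\,dr\,dr' .
\]
Since $a_{ij}\ge0$, each $\cE_a$ is convex in $\hat\zeta$ for fixed $\tau$. (This is the convexity of the Lov\'asz extension of a submodular function; see \cite{Ba}.) In these coordinates $\hat Z$ is an open set with convex fibers. A partition of unity gives a continuous section over $P$, and $\hat Z$ retracts onto it along segments. Hence $\hat Z$ is homotopy equivalent to $P$. $\Box$

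\medskip

\noindent{\bf Proof of Corollary \ref{cor}:} Let $Q_l(\sigma)=\sigma\cdot A\sigma/(\mu^l\cdot\sigma)$ and $Q_l(0)=0$. This function is homogeneous of degree one, and by (\ref{cnd}) it is concave on $\{\mu^l\cdot\sigma=1\}$. So it is concave and superadditive on $\R^n_+$. Being nonnegative, it is also nondecreasing. Thus $W_l=\{Q_l>8\pi\}$ and $P_{m,S}(\rho)$ are convex, which gives (i).

Let the strengths be equal, and write $Q=Q_0$. Then $W_l=(1+\gamma_l)W_0$, and the Minkowski sum in (i) is $\{Q>8\pi(m+\sum_S(1+\gamma_l))\}$. So (\ref{main}) becomes (\ref{gz}), once $\Gamma$ is identified.

Consider a balanced tree of mass $\rho$, and write $\mu=\bar\mu\,(1,\dots,1)$. By (B1), $Q(\sigma)=8\pi\bar\mu$, and therefore $w'=\frac12|\sigma|\nabla Q(\sigma)$. Concavity and homogeneity give $\nabla Q(\sigma)\cdot\rho\ge Q(\rho)$. Let $r(\xi)=\frac12\int_o^\xi|\sigma|$ and $\bar r=\max r$. By (B2) and (\ref{trho}),
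\[
\bar r\,Q(\rho)\le\max_\xi w(\xi)\cdot\rho\le t\cdot\rho=\int_0^{\bar r}\sum_{r(\xi)=r}Q(\sigma(\xi))\,dr .
\]
The integrand is at most $Q(\rho)$, by superadditivity and monotonicity. So it equals $Q(\rho)$ for almost every $r$. A level set of $r$ meets each $\cT_l$ at most once, and hence $Q(\rho)=8\pi n_k$ for some $k\ge1$.

Conversely let $Q(\rho)=8\pi n_k$, with $n_k=m+\sum_S(1+\gamma_l)>0$. Take the star with $m$ unmarked legs and the legs $\cT_l$, $l\in S$. Give each leg the length $1/\bar\mu$ and put the mass $\bar\mu\rho/n_k$ at its end. Then $w$ is nondecreasing and has the same value at all the ends, so the star is balanced. This proves (ii).

Finally assume $(H1)$ and $(H2)$. Then $a_{ij}>0$ for $i\ne j$ (see \cite{LZ,GZ}). Let $B=(a^{ij})_{i,j<n}$ and $y=(a_{jn})_{j<n}>0$. We have $(By)_i=-a^{in}a_{nn}\le0$. The off-diagonal entries of $B$ are nonnegative, so its largest eigenvalue has a nonnegative eigenvector. Pairing this eigenvector with $y$ shows that $B$ is negative semidefinite. Hence $A^{-1}$, and so $A$, has at most one positive eigenvalue. The vector $e=A^{-1}\mu^0$ is nonnegative and nonzero, so $e\cdot Ae=|e|>0$. Thus $x\cdot Ax\le0$ whenever $x\cdot Ae=\mu^0\cdot x=0$, which is (\ref{cnd}). $\Box$

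\medskip

\noindent{\bf Proof of Theorem \ref{thm-toda}:} Consider the vectors $4\pi\sum_{a\in\cB}\kappa^{l(a)}(v_a)$, over all lists and all $v_a\in\mathcal W$. Since $\kappa^0(v)$ has integer coordinates, their $i$-th coordinates form a locally finite set $\Sigma_i$. Since $A$ is positive definite, $\Gamma$ has measure zero. Decreasing $\rho$ slightly changes neither side of the formula, so we may assume that $\rho\notin\Gamma$ and $\rho_i\notin\Sigma_i$ for all $i$. We shall prove that for such $\rho$
\begin{equation}\label{todarad}
d(\cB)=\sum\Big\{\prod_a\det v_a\ :\ 4\pi\sum_a\kappa^{l(a)}(v_a)<\rho\Big\}.
\end{equation}
For $\cB=\cB_q$ the right side is the sum of the coefficients of $\cG_0^{\chi(M)-N+q}\prod_l\cG_l$ with $4\pi\kappa<\rho$. Modulo $q$ we have $\cG_0^q\equiv\cG_0(x_1^q,\dots,x_n^q)$, and for large $q$ only the constant term of this factor contributes. So the theorem follows from (\ref{todarad}) and Proposition \ref{local}.

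\medskip
\noindent\emph{Step 1: the Toda lattice.} Fix a leg and omit its label. With $y=4\pi\beta-\sum_j\sigma_j\alpha_j$, the radial equations are
\begin{equation}\label{lattice}
y'=\sum_jf_j\alpha_j,\qquad f_i'=-(y,\alpha_i)f_i .
\end{equation}
We use their Lax form \cite{Kos}. In the split real form, identify the Cartan subalgebra with its dual, and choose root vectors with $[e_i,e_{-j}]=\delta_{ij}\alpha_i$. Then $\mathcal L=y+\sum_i(e_i+f_ie_{-i})$ satisfies $\mathcal L'=[\mathcal L,\sum_if_ie_{-i}]$.

Let $\mathcal P=(\mathcal P_1,\dots,\mathcal P_n)$ be real generators of the invariant polynomials. By Chevalley's theorem, their restrictions to the Cartan subalgebra separate the orbits of $\mathcal W$, and their Jacobian there is a nonzero multiple of the product of the positive roots. The map $\mathcal I(\sigma,f)=\mathcal P(\mathcal L)-\mathcal P(4\pi\beta)$ is conserved by (\ref{lattice}). The set $\cM=\{\mathcal I=0,\ f\ge0\}\subset\R^{2n}$ has the following properties.

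(a) It is compact, because $(\mathcal L,\mathcal L)=(y,y)+2\sum_if_i$ is constant on it.

(b) We have $\mathcal I(\sigma,0)=\mathcal P(y)-\mathcal P(4\pi\beta)$. The zeros of this map are the points $\sigma=4\pi\kappa(v)$. They are nondegenerate, with sign $\det v$ up to a common factor.

(c) If $f_i=0$ at a point of $\cM$, then $\sigma_i=4\pi\kappa_i(v)$ for some $v$. To see this, conjugate by a one-parameter subgroup of the torus to remove $e_i$ in the limit. What remains has the same invariants and lies in the Levi subalgebra with simple roots $\alpha_j$, $j\ne i$. Its semisimple part is conjugate there to an element of the complex Cartan subalgebra which is congruent to $y$ modulo these $\alpha_j$. That element must be $4\pi v\beta$ for some $v$.

(d) The set $\cM^+=\cM\cap\{f>0\}$ is a regular level set of $\mathcal I$ in $\{f>0\}$, and it is parametrized by $c=\lim_{s\to\infty}(\log f+4\pi\mu s)\in\R^n$. Indeed, orbits in $\cM^+$ are global by (a). Along them $\sigma$ is monotone and $f'$ is bounded, so $f\to0$ and $y\to4\pi v\beta$ as $s\to\infty$. By (\ref{lattice}) this forces $(v\beta,\alpha_i)>0$ for all $i$, so $v=1$. Thus $\sigma\to0$ exponentially and $c$ exists. The rank of $d\mathcal I$ is constant along orbits, and by (b) it is full near the limit. Conversely, for each $c$ the contraction principle gives a unique solution near $s=\infty$ with this limit and with $\sigma\to0$. It depends continuously on $c$ and lies in $\cM^+$, so it is global.

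\medskip
\noindent\emph{Step 2: reduction to finite dimensions.} In this step $\pm$ denotes a sign independent of $\rho$. For $U=(U^a)$ with $U^a\in C([0,\infty])^n$ put
\[
f_i^a=e^{U_i^a-4\pi\mu_i^{l(a)}s},\qquad\sigma^a=\int_s^\infty f^a,\qquad\Theta(U)^a=U^a+\int_s^\infty A\sigma^a .
\]
Fix $a_0\in\cB$ and consider the system
\[
\Theta(U)^a-\Theta(U)^a(0)=0,\qquad U^a(0)-U^{a_0}(0)=0,\qquad\log\sum_a\sigma^a(0)-\log\rho=0 .
\]
Write $U^a=u^a+U^a(0)$. The last two equations express the constants $U^a(0)$ as functions of $u$, and the first then becomes $u=T_\infty(u)$. So this system has degree $\pm d(\cB)$.

The map $\Theta$ is a compact perturbation of the identity and is injective by Gronwall's inequality. Its derivative is the identity plus a Volterra operator. So $\Theta$ is a diffeomorphism onto an open set, with local degree $1$. In the variable $\Theta(U)$ the first equation is linear and says that $\Theta(U)^a$ is a constant $c^a$. We eliminate it and use (d). This shows that $\pm d(\cB)$ is the Brouwer degree of the equations $f^a=f^{a_0}$, $\sum_a\sigma^a=\rho$ on $\prod_a\cM_a^+$. This product is a connected regular level set. Therefore $d(\cB)=\pm\delta_0$, where $\delta_0$ is the degree of the system
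\[
\mathcal I_a(\sigma^a,f)=0\quad(a\in\cB),\qquad z_i:=\sum_a\sigma_i^a-\rho_i=0\quad(i\in I)
\]
in the unknowns $\sigma^a\in\R^n$ and $f\in(0,\infty)^n$.

\medskip
\noindent\emph{Step 3: counting.} On the compact set where all $\mathcal I_a(\sigma^a,f)=0$ and $f\ge0$, the functions $f_i$ and $z_i$ have no common zero, by (c) and $\rho_i\notin\Sigma_i$. For $1\le j\le n$ modify the system as follows: for each $i\le j$, replace the equation $z_i=0$ by $f_i=0$, and the condition $f_i>0$ by $z_i<0$. The zero set is still compact. Let $\delta_j$ be the degree.

To compare $\delta_{j-1}$ and $\delta_j$, drop the $j$-th inequality and use $\min(f_j,-z_j)=\tau$ as the $j$-th equation. For $\tau\ge0$ the zeros stay in a compact subset of the domain, and for large $\tau$ there are none. For $\tau=0$ they split into the part where $f_j=0$ and $z_j<0$, of degree $\delta_j$, and the part where $z_j=0$ and $f_j>0$, of degree $-\delta_{j-1}$. Hence $\delta_j=\delta_{j-1}$.

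By (b), $\delta_n$ is the right side of (\ref{todarad}), up to a sign independent of $\rho$. For small $\rho$ that side equals $1$, and $d(\cB)=1$ by Proposition \ref{raddeg}. This fixes the sign and proves (\ref{todarad}). $\Box$

\end{document}
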